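\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb,enumerate}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

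\title{Spectral gaps of Noether--Lefschetz loci in complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a smooth, compact complete intersection in a Shimura variety. We show that the loci cut out on $V$ by the special subvarieties of codimension less than $\frac12\dim V$ are irreducible, and that their first Laplace eigenvalues are bounded away from zero. When $V$ is general of large degree, the same holds in every codimension less than $\dim V$. In particular, the Noether--Lefschetz curves on such a surface form an expander family, and their gonalities grow linearly with their genera.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Noether--Lefschetz loci}

Let $X=\Gamma\bs D$ be a connected Shimura variety of neat level, equipped with the Bergman metric. By a \emph{special subvariety} we mean a finite immersion $Z=\Gamma'\bs D'\to X$, where $D'\subset D$ comes from a Shimura subdatum and $\Gamma'$ is the stabilizer of $D'$ in a congruence subgroup of $\Gamma$. For a compact subvariety $V\subset X$, the associated \emph{Noether--Lefschetz locus} is
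\[
Y_Z=V\times_X Z\subset Z.
\]
When $X$ is a moduli space of K3 surfaces or abelian varieties, $Y_Z$ parametrizes members of the family $V$ together with extra Hodge classes of a given type. For $Y\subset Z$ compact of pure positive dimension, set
\[
\Var_Y(\varphi)=\inf_{a\in\bR}\int_Y(\varphi-a)^2,
\qquad
\lambda_1(Y)=\inf_\varphi\frac{\int_Y|d\varphi|^2}{\Var_Y(\varphi)}.
\]
Here $\varphi\in C^\infty(Z)$ is non-constant on $Y$, the integrals are over the smooth locus of $Y$, and $d\varphi$ is the differential along $Y$. If $Y$ is smooth and connected, then $\lambda_1(Y)$ is the first non-zero eigenvalue of the Laplacian for the induced metric. This paper is concerned with the following question.

\begin{question}\label{q_gap}
For which $V$ is there a constant $\lambda>0$ such that $\lambda_1(Y_Z)\ge\lambda$ for all special subvarieties $Z$ of codimension less than $\dim V$?
\end{question}

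For $V=X$, such a bound is the uniform version of property $(\tau)$, which began with Selberg's $3/16$ theorem \cite{selberg} and was completed by Burger--Sarnak \cite{bs} and Clozel \cite{clozel}. If $Z$ runs only over covers of $X$, then the $Y_Z$ are covers of $V$, and the question becomes one about Cayley graphs \cite{brooks}. This is the setting of Ellenberg--Hall--Kowalski \cite{ehk}, who deduce the growth of gonality and several arithmetic consequences.

In general, the $Y_Z$ are neither locally symmetric nor covers of a fixed space. The best known problem of this kind is McMullen's conjecture that the orbit graphs of the arithmetic Teichm\"uller curves in genus 2 are expanders; see \cite{jm}. Question \ref{q_gap} is its counterpart for Shimura varieties, and we know of no previous answer for any $V$ that is not totally geodesic. If $V$ is a very general complete intersection, then each $Y_Z$ is smooth and connected by the theorems of Bertini and Lefschetz, but these give no uniform bound. Ancona--Gayet \cite{ag1,ag2} bound $\lambda_1$ from below for random submanifolds of a fixed projective manifold, with estimates that depend on the degree. Here the ambient manifold $Z$ varies, and one set of equations has to serve for all $Z$.

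We answer Question \ref{q_gap} for complete intersections, in the following two ranges. Let $X^*$ be the Baily--Borel compactification \cite{bb}, and let $L$ be a very ample line bundle on $X^*$ whose sections are the modular forms of some weight. By a \emph{smooth complete intersection} we mean the transverse zero locus $V\subset X$ of sections $s_1,\ldots,s_c$ of ample line bundles. If $X$ is not compact, we require the $s_i$ to be sections of powers of $L$ with no common zero on $X^*\smallsetminus X$. Thus, $V$ is always compact.

\begin{thm}\label{thm_all}
Let $V\subset X$ be any smooth complete intersection. There is a constant $\lambda>0$ such that, for every special subvariety $Z$ of codimension $q$ with $\dim V\ge 2q+1$, the locus $Y_Z$ is normal and irreducible of dimension $\dim V-q$, and
\[
\lambda_1(Y_Z)\ge\lambda.
\]
\end{thm}

For example, Theorem \ref{thm_all} applies to all Noether--Lefschetz divisors on a smooth complete intersection of dimension at least 3 in a moduli space of quasi-polarized K3 surfaces with level structure. It fails for $q=1$ and $\dim V=2$, see Remark \ref{rem_sharp}. To reach all loci of positive dimension, we let the equations be general. For a compact set $K\subset X$, let $\cS_m(K)\subset H^0(X^*,L^m)^{\oplus c}$ be the open set of tuples whose common zeros in $X^*$ lie in the interior of $K$.

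\begin{thm}\label{thm_general}
Fix $c\ge1$ and a compact set $K\subset X$. For all sufficiently large $m$, there is a dense open subset of $\cS_m(K)$, in the Euclidean topology, each of whose members cuts out a smooth complete intersection $V$ with the following property. There is a constant $\lambda>0$ such that, for every special subvariety $Z$ of codimension $q<\dim V$, the locus $Y_Z$ is reduced and irreducible of dimension $\dim V-q$, and $\lambda_1(Y_Z)\ge\lambda$.
\end{thm}

If $X$ is compact, one takes $K=X$. Otherwise, $\cS_m(K)$ is non-empty for all $m$ as soon as $c>\dim(X^*\smallsetminus X)$ and $K$ is large enough. Because the condition on $V$ is open, it holds for many $V$ defined over number fields.

\begin{cor}\label{cor_gon}
Let $V$ be as in Theorem \ref{thm_general}. There is a constant $\epsilon>0$ such that, for every special subvariety $Z$ of codimension $\dim V-1$, the normalization $\widetilde Y_Z$ of the curve $Y_Z$ satisfies
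\[
\gon(\widetilde Y_Z)\ge\epsilon\cdot g(\widetilde Y_Z).
\]
\end{cor}

This is the analogue of Abramovich's bound for modular curves \cite{abr}. Its order of growth is the largest possible.

\subsection{Geodesic slices}

The main difficulty is that the special subvarieties need not be uniformly transverse to $V$. In the complex ball, for instance, every tangent hyperplane is tangent to a totally geodesic hypersurface, and the special hypersurfaces are dense among these whenever they exist. We therefore study the intersections of the preimage of $V$ in $D$ with \emph{all} translates $gD'$, rational or not. We call these intersections \emph{slices}. They are non-compact, but the pointed slices form a compact family.

We show in \S\ref{sec_gap} that, if every slice is reduced and irreducible, then the spectral gap passes from $Z$ to $Y_Z$. The proof is a discretization argument in the style of \cite{csc}, together with a recurrence theorem of Benoist--Quint \cite{bq} to deal with the cusps.

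Irreducibility is proven in two steps. In \S\ref{sec_tang}, we control the singularities of the slices, either by an analogue of Zak's theorem on tangencies \cite{zak,fl} or by counting parameters. In \S\ref{sec_irr}, we adapt Bott's proof of the Lefschetz theorem \cite{bott,sommese} to the non-compact domain $D'$. (See \cite{nr} for Lefschetz theorems on non-compact manifolds obtained by $L^2$ methods.) For curves, connectedness is not enough, and paths must also be kept away from the singular points. We do this with logarithmic poles, as in the theory of Seshadri constants \cite{dem}, and it is here that $m$ must be large.

\subsection{Further directions}

Question \ref{q_gap} remains open for subvarieties that are not complete intersections. For surfaces, one may also hope to replace the genericity in Theorem \ref{thm_general} by a Hodge-theoretic condition, at the cost of passing to components.

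\begin{question}
Let $V$ be a Hodge generic surface in an orthogonal or unitary Shimura variety. Do the irreducible components of the Noether--Lefschetz curves on $V$ have a uniform spectral gap?
\end{question}

Our arguments use both the compactness of $V$ and the positivity of its equations. In particular, they do not apply to McMullen's conjecture.

\section{Slices}

Let $G=\Aut(D)^0$, and view $\Gamma$ as a torsion-free lattice in $G$. A complete, totally geodesic complex submanifold $D'\subset D$ is an orbit of a connected semisimple subgroup $H\subset G$ without compact factors. There are finitely many such $H$ up to conjugacy, and two totally geodesic orbits of $H$ are parallel, so differ by an element of its centralizer. Thus, there are finitely many $D'$ up to the action of $G$, and we may treat them one at a time.

Fix $D'$, $H$, and a base point $o\in D'$. Let $d$ be the dimension and $q$ the codimension of $D'$. We assume throughout that
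\[
e:=d-c=\dim V-q\ge1.
\]
Metric balls in $D'$ are denoted $B(z,R)$. By the \emph{standard chart} at $z$ we mean a fixed bounded realization of $D'$ centered at $o$, transported to $z$ by an element of $H$.

Let $s=(s_1,\ldots,s_c)$ be the section cutting out $V$. It is a section of a direct sum $E$ of line bundles, to which we give metrics of positive curvature. On powers of $L$, we use the Petersson metric. The Petersson norm of a local generator of $L$ at a boundary point tends to infinity at that point, so in all cases
\[
|s|\colon X\to\bR\quad\text{is proper}.
\]

\begin{defn}
Let $\cF=\Gamma\bs G$. For a \emph{frame} $\xi=\Gamma g\in\cF$, let $\iota_\xi\colon D'\to X$ be the immersion $z\mapsto\Gamma gz$. The \emph{slice} associated to $\xi$ is
\[
Y_\xi=\iota_\xi^{-1}(V)\subset D'.
\]
We write $s$ also for $\iota_\xi^*s$. With $\nabla$ the Chern connection along $D'$, set
\[
J=|{\textstyle\bigwedge^c}\nabla s|,\qquad \sigma=|s|+J,\qquad Y_\xi^\circ=\{y\in Y_\xi: J(y)\ne0\}.
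\]
We call $Y_\xi$ \emph{reduced} if $Y_\xi^\circ$ is dense in $Y_\xi$, and \emph{integral} if in addition $Y_\xi^\circ$ is non-empty and connected.
\end{defn}

A reduced slice is a reduced local complete intersection of pure dimension $e$. We have $Y_{\xi h}=h^{-1}Y_\xi$ for $h\in H$, and the frames $\xi$ for which $\iota_\xi(o)$ lies in a given compact subset of $X$ form a compact set. We will repeatedly use these two facts to move a point of $D'$ to $o$ and then argue by compactness. If $Z$ is a special subvariety whose domain is a translate of $D'$, then
\[
Z=\Delta\bs D',\qquad Y_Z=\Delta\bs Y_\xi
\]
for some frame $\xi$ and some group $\Delta$ of isometries acting freely on $D'$. Constants denoted $C$ may depend on $s$, but never on $\xi$ or $Z$.

For a smooth function $u$, let $\cL u(v)=\frac12(\Hess u(v,v)+\Hess u(iv,iv))$ be its Levi form, computed in holomorphic coordinates. We write $\cL u\le-\kappa$ on a subspace if $\cL u(v)\le-\kappa|v|^2$ there, and similarly for lower bounds.

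\begin{lem}\label{lem_levi}
For each compact subset of $X$, there is a constant $\kappa>0$ such that the following hold at all points of $D'$ mapped into it by some $\iota_\xi$.
\begin{enumerate}[(a)]
\item Where $s\ne0$, we have $\cL\log|s|^2\le-\kappa$ on some complex $2$-plane.
\item For any non-vanishing local holomorphic section $\beta$ of $\iota_\xi^*E^\vee$, we have $\cL\log|\beta|^2\ge\kappa$.
\end{enumerate}
If $E=(L^m)^{\oplus c}$, we may take $\kappa=m\kappa_0$, where $\kappa_0>0$ depends only on $X$ and $L$.
\end{lem}

\begin{proof}
For a holomorphic section $s$ of a Hermitian bundle with curvature $\Theta$, the quantity $\cL\log|s|^2(v)$ is a fixed positive multiple of
\begin{equation}\label{eq_levi}
-\frac{\langle\Theta(v,\bar v)s,s\rangle}{|s|^2}+\frac{|\nabla_vs|^2|s|^2-|\langle\nabla_vs,s\rangle|^2}{|s|^4}.
\end{equation}
The second term is non-negative, which gives (b). It vanishes on $\{v:\nabla_vs\in\bC s\}$, a subspace of dimension at least $d-c+1\ge2$, which gives (a).
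\end{proof}

\begin{lem}\label{lem_cont}
Suppose that every slice is reduced.
\begin{enumerate}[(a)]
\item The currents of integration $[Y_\xi]$ depend continuously on $\xi$. In particular, the volume of $Y_\xi\cap B(z,R)$ is bounded in terms of $R$.
\item For every $\epsilon>0$, there is a $t\in\bR$ such that $\log|s(z)|^2\le t$ implies $\dist(z,Y_\xi)<\epsilon$, for all $\xi$ and $z$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the continuity of the zero cycle of a holomorphic map whose zero set has the expected dimension; see \cite{chirka}. If (b) fails, there are frames $\xi_j$ with $|s(\iota_{\xi_j}(o))|\to0$ and $Y_{\xi_j}\cap B(o,\epsilon)=\emptyset$. As $|s|$ is proper, we may assume that $\xi_j\to\xi$. Then $o\in Y_\xi$, so $B(o,\epsilon)$ contains a point of $Y_\xi^\circ$. This transverse zero persists for nearby frames, a contradiction.
\end{proof}

The only automorphic input is the following theorem.

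\begin{thm}[Property $(\tau)$]\label{thm_tau}
There is a constant $\lambda_X>0$ such that
\[
\int_Z|dF|^2\ge\lambda_X\Var_Z(F)
\]
for every special subvariety $Z$ of $X$ and every bounded smooth function $F$ on $Z$.
\end{thm}

Indeed, $Z$ is finitely covered by a product of congruence quotients of simply connected, almost simple $\bQ$-groups of bounded dimension. Each of these has a spectral gap independent of the level \cite{clozel}, and the gap depends only on the underlying real group \cite[\S4]{emmv}.

\section{Tangencies}\label{sec_tang}

\subsection{Arbitrary complete intersections}

In the classical theorem on tangencies, the contact locus is compact. Here it is not, and we use instead the perturbation underlying Omori's maximum principle \cite{omori}.

\begin{prop}\label{prop_zak}
For every frame $\xi$, we have $\dim(Y_\xi\smallsetminus Y_\xi^\circ)\le q-1$. In particular, if $\dim V\ge2q+1$, then every slice is reduced and normal.
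\end{prop}

\begin{proof}
If $q=0$, the slices are transverse, so assume $q\ge1$. Let $\cC\subset\iota_\xi^*\Omega^1_X$ be the conormal bundle of $D'$, of rank $q$. The bundle $\Omega^1_X$ is Griffiths semi-positive, and $\cC$ is a parallel subbundle because $D'$ is totally geodesic. Hence $\cC$ is Griffiths semi-positive. Along $Y_\xi$, the derivative of $s$ identifies $\iota_\xi^*E^\vee$ with a second subbundle of $\iota_\xi^*\Omega^1_X$, the conormal bundle of $V$. Let
\[
T=\{(z,\ell): z\in Y_\xi,\ \ell\text{ a line in }\cC_z\cap E^\vee_z\}\subset\bP(\cC).
\]
This is a closed analytic subset whose image in $D'$ is $Y_\xi\smallsetminus Y_\xi^\circ$. Suppose that it has an irreducible component $T_0$ of dimension at least $q$.

Each line $\ell$ carries two norms, one from $E^\vee$ and one from $\Omega^1_X$. The function
\[
f(z,\ell)=\log|v|^2_{E^\vee}-\log|v|^2_{\Omega^1_X},\qquad 0\ne v\in\ell,
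\]
is bounded on $T$, because $V$ is smooth and compact. Let $\rho$ be the logarithm of the Bergman kernel of $D'$ on the diagonal, which is an exhaustion function with bounded Levi form. Take $\kappa$ as in Lemma \ref{lem_levi} for the compact set $V$, and choose $\epsilon>0$ with $\epsilon\cL\rho\le\kappa/2$. Then $f-\epsilon\rho$ attains its maximum on $T_0$, say at $(z_0,\ell_0)$.

Choose a local holomorphic section $\alpha$ of $\cC$ such that $\alpha(z_0)$ spans $\ell_0$ and $\nabla\alpha(z_0)=0$. Its graph has codimension $q-1$ in $\bP(\cC)$, so the analytic set
\[
S=\{z:(z,\bC\alpha(z))\in T_0\}
\]
has positive dimension at $z_0$. Applying to $\alpha$ a local holomorphic map $\Omega^1_X\to E^\vee$ that is left inverse to the inclusion along $V$, we obtain a holomorphic section $\beta$ of $\iota_\xi^*E^\vee$ near $z_0$ which agrees with $\alpha$ on $S$. The function
\[
\log|\beta|^2_{E^\vee}-\log|\alpha|^2_{\Omega_X^1}-\epsilon\rho
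\]
therefore has a local maximum on $S$ at $z_0$. On the other hand, $\cL\log|\alpha|^2\le0$ at $z_0$ by \eqref{eq_levi}, so by Lemma \ref{lem_levi}(b) this function is strictly plurisubharmonic near $z_0$. This contradicts the maximum principle, and proves the first claim.

Every component of $Y_\xi$ has dimension at least $e$. If $\dim V\ge2q+1$, then $q-1\le e-2$. Thus, $Y_\xi$ is a local complete intersection which is smooth in codimension 1, and hence normal.
\end{proof}

\subsection{General complete intersections}

We now take $E=(L^m)^{\oplus c}$. For a germ $f\colon(\bC^d,0)\to\bC^c$, let $\cJ\subset\cO_{\bC^d,0}$ be the ideal generated by the components of $f$ and the $c\times c$ minors of $df$, and let $\fm$ be the maximal ideal. Trivializing $L$, we obtain such an ideal at each point of each slice, independent of the trivialization. The first step in the next proof is a theorem of Tougeron \cite{tougeron}, whose argument we recall.

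\begin{lem}\label{lem_jets}
There are integers $k,\tau,m_1\ge1$ with the following property. For $m\ge m_1$ and almost every $s\in H^0(X^*,L^m)^{\oplus c}$, and for every frame $\xi$, the set $\iota_\xi(Y_\xi\smallsetminus Y_\xi^\circ)$ has at most $k$ elements, and $\fm^\tau\subset\cJ$ at each point of $Y_\xi$.
\end{lem}

\begin{proof}
Let $W_\tau$ be the algebraic set of $(\tau+1)$-jets for which $\dim\cO/(\cJ+\fm^{\tau+1})>\tau$. Outside $W_\tau$, Nakayama's lemma gives $\fm^\tau\subset\cJ$. In particular, $W_{\tau'}$ is contained in the preimage of $W_\tau$ for $\tau'\ge\tau$. Represent a point of $W_\tau$ by a polynomial map, and add to it a general homogeneous map of degree $\tau+2$. By Sard's theorem, the result vanishes transversally away from the origin, so its jet lies outside $W_{\tau'}$ for large $\tau'$. Applying this on each irreducible component of $W_\tau$, we see that the codimension of $W_\tau$ tends to infinity.

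Choose $\tau$ such that the real codimension of $W_\tau$ exceeds $\dim_\bR G$, and choose $k$ such that $2(k+1)>\dim_\bR G$. For large $m$, the bundle $L^m$ generates $(\tau+1)$-jets at each point of $X$, and $1$-jets at any $k+1$ distinct points. The pairs $(s,\xi)$ for which the jet of $\iota_\xi^*s$ at $o$ lies in $W_\tau$ then form a countable union of manifolds of dimension less than that of the space of sections.

The same is true of the tuples $(s,\xi,z_0,\ldots,z_k)$ for which the $z_i\in Y_\xi\smallsetminus Y_\xi^\circ$ have distinct images in $X$. Indeed, each $z_i$ moves in $d$ complex dimensions and imposes $c+(d-c+1)=d+1$ complex conditions. Both sets therefore project to sets of measure zero.
\end{proof}

The next statement controls also the points at which a slice is only nearly singular. It is essential that $r$ and $M$ do not depend on $m$.

\begin{prop}\label{prop_loj}
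Let $K\subset X$ be compact. There are constants $r\in(0,\frac13)$ and $M$ such that, for $m\ge m_1$, every $s$ in a dense open subset of $\cS_m(K)$ vanishes transversally on $X$ and has the following property:
\begin{quote}
$(*)$\ There is a $\gamma>0$ such that, for every frame $\xi$, there are points $p_1,\ldots,p_j\in B(o,2r)$, not necessarily distinct, with $0\le j\le M$ and
\[
\sigma(z)\ge\gamma\prod_{i=1}^j\dist(z,p_i)\qquad\text{for all }z\in B(o,r).
\]
\end{quote}
\end{prop}

\begin{proof}
Let $\cF_K$ be the compact set of frames for which $\iota_\xi(\overline{B(o,r)})$ meets $K$. Choose $r$ so small that $\iota_\xi$ is injective on $\overline{B(o,r)}$ for all $\xi\in\cF_K$, and set $M=k\tau^d$. For $\xi\notin\cF_K$, the function $|s|$ is uniformly bounded below on $B(o,r)$, and we take $j=0$. Let $s_0\in\cS_m(K)$ vanish transversally and satisfy the conclusion of Lemma \ref{lem_jets}; such sections are dense. By compactness, it suffices to prove the estimate for all $(s,\xi)$ near a given pair $(s_0,\xi_0)$ with $\xi_0\in\cF_K$.

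For the pair $(s_0,\xi_0)$, the function $\sigma$ has at most $k$ zeros in $\overline{B(o,r)}$. Outside any fixed neighborhood of them, $\sigma$ remains bounded below for nearby pairs. At one of these zeros, take coordinates $z_1,\ldots,z_d$ on a small closed polydisc in $B(o,2r)$, and write
\[
z_i^\tau=\sum_l a_{il}\,g_l,
\]
where the $g_l$ are the given generators of $\cJ$. Let $g_l'$ be the corresponding functions for $(s,\xi)$, and let $\Phi=(\sum_la_{il}g_l')_{i=1}^d$. Then $|\Phi|\le C\sigma$. The map $\Phi$ is uniformly close to $(z_1^\tau,\ldots,z_d^\tau)$, so by Rouch\'e's theorem it is a branched covering of degree $\tau^d$ over a fixed ball around $0$.

For a linear form $\ell$ of norm 1, the function
\[
N_\ell(x,t)=\prod_{p\in\Phi^{-1}(x)}(t-\ell(p)),
\]
where points are counted with multiplicity, is a polynomial in $t$ whose coefficients are bounded holomorphic functions of $x$. For $z$ in a fixed smaller polydisc we have $N_\ell(\Phi(z),\ell(z))=0$, so Cauchy's estimate gives
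\[
\prod_{p\in\Phi^{-1}(0)}|\ell(z-p)|=|N_\ell(0,\ell(z))|\le C|\Phi(z)|.
\]
The average of $\log|\ell(v)|$ over $\ell$ differs from $\log|v|$ by a constant. Hence
\[
\prod_{p\in\Phi^{-1}(0)}|z-p|\le C\sigma(z).
\]
We take for $p_1,\ldots,p_j$ the union of the sets $\Phi^{-1}(0)$. As all distances involved are less than 1, the estimate follows.
\end{proof}

\section{Irreducibility}\label{sec_irr}

\subsection{Lowering paths}

In Bott's argument, paths are moved toward the zero locus by the gradient flow of $\log|s|^2$. On $D'$, flow lines may escape to infinity. We use instead a local modification which gains a definite amount at each step.

\begin{lem}\label{lem_descent}
Let $O\subset D'$ be open, let $u\colon O\to[-\infty,\infty)$ be continuous, and let $A\subset O$. Suppose that there are constants $\rho,C,\kappa>0$ such that, for all $z\in A$:
\begin{itemize}
\item $B(z,\rho)\subset O$, and $u$ is smooth on this ball with $C^3$ norm at most $C$, and
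\item $\cL u\le-\kappa$ on a complex $2$-plane at $z$.
\end{itemize}
Then there is a $\delta\in(0,1)$ with the following properties.
\begin{enumerate}[(a)]
\item For each $z\in A$, there is a point $z'\in O$ with $u(z')\le u(z)-\delta$.
\item Let $l\in\bR$. Consider a path in $\{u\le l\}$ with endpoints in $\{u\le l-\delta\}$, and suppose that all of its points with $u>l-\delta$ lie in $A$. Then its endpoints can be joined by a path in $\{u\le l-\delta\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Work in the standard chart at $z\in A$. Every real hyperplane in a complex $2$-plane contains a complex line. It follows that the Hessian of $u$ at $z$ has two eigenvalues at most $-2\kappa'$, where $\kappa'>0$ is independent of $z$. Let $\Pi$ be the corresponding real $2$-plane. By the $C^3$ bound, the Hessian is at most $-\kappa'$ in the directions of $\Pi$ throughout a ball $B_z$ of uniform radius around $z$. Let $r_0$ be small compared to this radius, and set $\delta=\kappa'r_0^2/4$. For $y\in\frac12B_z$, a unit vector $v\in\Pi$, and $0\le t\le r_0$, we have
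\begin{equation}\label{eq_concave}
u(y+tv)\le u(y)+t\,du_y(v)-\kappa't^2/2.
\end{equation}
We can always choose $v$ with $du_y(v)\le0$, and we then call the segment from $y$ to $y+r_0v$ \emph{descending}. Along it $u\le u(y)$, and at its end $u\le u(y)-\delta$. This proves (a).

For (b), suppose first that the path $y\colon[0,1]\to\{u\le l\}$ lies in $\frac12B_z$. The set
\[
\{(x,v):x\in[0,1],\ v\in\Pi,\ |v|=1,\ du_{y(x)}(v)<\kappa'r_0/4\}
\]
is open in $[0,1]\times S^1$, and its fibers over $[0,1]$ are non-empty and connected. It is therefore path connected. By \eqref{eq_concave}, the map $(x,v)\mapsto y(x)+r_0v$ sends it into $\{u\le l-\delta\}$. Together with descending segments at $y(0)$ and $y(1)$, this gives the required path.

In general, divide the path into arcs of diameter less than $r_0$. At each division point with $u>l-\delta$, insert a trip along a descending segment and back. The path is now a concatenation of pieces of diameter $O(r_0)$, which lie in $\{u\le l\}$ and have endpoints in $\{u\le l-\delta\}$. Any piece not contained in $\{u\le l-\delta\}$ contains a point $z\in A$. It therefore lies in $\frac12B_z$, and the previous case applies.
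\end{proof}

\begin{cor}\label{cor_sublevel}
Suppose that every slice is reduced. Then every slice is non-empty, and for every $t\in\bR$, any two points of $Y_\xi$ are joined by a path in $\{\log|s|^2\le t\}$.
\end{cor}

\begin{proof}
Let $u=\log|s|^2$. For any $b>t$, Lemma \ref{lem_descent} applies to $A=\{t-1\le u\le b\}$, by Lemma \ref{lem_levi}(a) and the properness of $|s|$. Repeated use of Lemma \ref{lem_descent}(a) shows that $\inf u=-\infty$, so $Y_\xi\ne\emptyset$ by Lemma \ref{lem_cont}(b). Any path between two points of $Y_\xi$ lies in $\{u\le b\}$ for some $b$, and finitely many applications of Lemma \ref{lem_descent}(b) replace it by a path in $\{u\le t\}$.
\end{proof}

\subsection{Normal slices}

\begin{prop}\label{prop_normal}
If $\dim V\ge2q+1$, then every slice is integral.
\end{prop}

\begin{proof}
By Proposition \ref{prop_zak} and Corollary \ref{cor_sublevel}, every slice is reduced, normal, and non-empty, so it suffices to show that it is connected. Suppose that $Y_\xi=Y'\sqcup Y''$, with both parts closed and non-empty. By Corollary \ref{cor_sublevel} and Lemma \ref{lem_cont}(b), there are paths from $Y'$ to $Y''$ that stay arbitrarily close to $Y_\xi$. Hence there are points $y_j'\in Y'$ and $y_j''\in Y''$ with $\dist(y_j',y_j'')\to0$.

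Write $y_j'=h_jo$ with $h_j\in H$. After passing to a subsequence, the frames $\xi h_j$ converge to a frame $\xi_\infty$. By Lemma \ref{lem_cont}(a) and Bishop's compactness theorem \cite{chirka}, we may also assume that $h_j^{-1}Y'$ and $h_j^{-1}Y''$ converge to effective analytic cycles whose sum is $[Y_{\xi_\infty}]$. By Lelong's lower bound on volume, both cycles pass through $o$. As $Y_{\xi_\infty}$ is reduced, it follows that $o$ lies on two different irreducible components of $Y_{\xi_\infty}$. This contradicts normality.
\end{proof}

\begin{rem}\label{rem_sharp}
Let $X$ be a compact quotient of the $3$-ball containing an embedded special curve, and let $Z$ be a special surface through this curve. There are smooth surfaces $V\subset X$ of large degree containing the curve. The divisor $Y_Z$ is ample on $Z$ and has a component of negative self-intersection, so it is reducible. Thus, some genericity is needed in Theorem \ref{thm_general}.
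\end{rem}

\subsection{Slices with isolated singularities}

\begin{prop}\label{prop_isolated}
Given $r$ and $M$, there is an $m_0$ with the following property. If $m\ge m_0$ and $s\in\cS_m(K)$ satisfies $(*)$, then every slice is integral.
\end{prop}

\begin{proof}
By $(*)$, the set $Y_\xi\smallsetminus Y_\xi^\circ$ is discrete for every $\xi$. As $e\ge1$, every slice is reduced, and hence non-empty by Corollary \ref{cor_sublevel}. Fix $\xi$. We must show that $Y_\xi^\circ$ is connected.

Choose a maximal $r$-separated subset of $D'$, apply $(*)$ around each of its points, and let $P$ be the union, with multiplicities, of the resulting finite sets. The number of points of $P$ in any unit ball is bounded in terms of $r$, $M$, and $D'$. Fix a function $g\le0$ supported in $B(o,1)$, smooth away from $o$, and equal to $\log|z|^2$ near $o$ in the standard chart. Its Levi form is bounded below away from $o$. Let $g_p$ be a translate of $g$ centered at $p$, and set $w=\sum_{p\in P}g_p$. On $O=D'\smallsetminus P$, we have
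\begin{equation}\label{eq_w}
w\le0,\qquad\cL w\ge-C_1,\qquad e^{w/2}\le C\sigma,\qquad|dw|\le Ce^{-w/2},
\end{equation}
where $C_1$ depends only on $r$, $M$, and $D'$. The third inequality is $(*)$. For the fourth, let $\rho=\min(1,\dist(\cdot,P))$, and note that $|dw|\le C/\rho$ and $e^{w/2}\le C\rho$. Choose $m_0>3C_1/\kappa_0$, and set
\[
u=\log|s|^2-3w\colon O\to[-\infty,\infty).
\]
By Lemma \ref{lem_levi}, at each point of $O\smallsetminus Y_\xi$ we have $\cL u\le3C_1-m\kappa_0<0$ on a complex $2$-plane. Since $|s|^2\le e^u$, each sublevel set of $u$ maps to a compact subset of $X$, so all derivatives of $s$ are bounded near it.

Where $J\ne0$, let $\nu$ be the shortest tangent vector with $\nabla_\nu s=-s$. The flow of $\nu$ for time $x$ multiplies $|s|$ by $e^{-x}$, and $|\nu|\le C|s|/J$ on each sublevel set of $|s|$.

\smallskip
\emph{Step 1. For $t$ sufficiently negative, $\{u\le t\}$ admits a continuous map to $Y_\xi^\circ$ which is the identity on $Y_\xi\smallsetminus P$.} By \eqref{eq_w}, on this set we have $|s|\le Ce^{t/2}\sigma^3$. Thus $J>0$ and $|s|\le\epsilon J^2$, where $\epsilon$ is as small as we wish. Consider a flow line of $\nu$ starting at a point where $J=J_0$. As long as $J\ge J_0/2$, its length is at most $C\epsilon J_0$. Since $J$ is Lipschitz, for small $\epsilon$ the inequality $J\ge J_0/2$ persists for all time. The flow therefore converges, locally uniformly, to the required map.

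\smallskip
Fix such a $t$ and two points of $Y_\xi\smallsetminus P$. They are joined by a path in $O$, which lies in $\{u\le b\}$ for some $b>t$. By Step 1, it is enough to join them in $\{u\le t\}$. Lemma \ref{lem_descent} does not apply near $P$, so there we use $\nu$ instead.

\smallskip
\emph{Step 2. There is a $W>0$ such that every path in $\{u\le b\}$ can be deformed, fixing points of $Y_\xi$ and without increasing $u$, to a path all of whose points with $u>t-1$ satisfy $w\ge-W-2$.} On $\{u<b+1\}$, we have $|s|\le Ce^{3w/2}$. If also $w\le-W$ with $W$ large, then \eqref{eq_w} gives successively
\[
|s|\le\sigma/2,\qquad J\ge e^{w/2}/C,\qquad|\nu|\le Ce^w,\qquad|dw(\nu)|\le Ce^{w/2}.
\]
Let $T=b-t+2$, and take $W$ so large that $|dw(\nu)|\le1/(3T)$ in this region. Away from $Y_\xi$, we then have $du(\nu)=-2-3\,dw(\nu)\le-1$ there.

Let $\chi\colon\bR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-W-1]$, and supported in $(-\infty,-W)$. Flow along $\chi(w)\nu$ for time $T$. The speed is bounded, $u$ does not increase, and $w$ changes by at most $1/3$, so the flow exists on $\{u\le b\}$ for this time. A point which ends in $\{w<-W-2\}$ has had $\chi(w)=1$ throughout, so it ends in $\{u\le t-2\}$. This proves the claim.

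\smallskip
\emph{Step 3.} On the set $A=\{t-1\le u\le b,\ w\ge-W-2\}$, both $|s|$ and the distance to $P$ are bounded below. Hence Lemma \ref{lem_descent} applies to $A$, and gives a constant $\delta$. If our two points are joined in $\{u\le l\}$ with $t\le l\le b$, then by Step 2 and Lemma \ref{lem_descent}(b) they are joined in $\{u\le l-\delta\}$. After finitely many repetitions, they are joined in $\{u\le t\}$. As $Y_\xi\smallsetminus P$ is dense in $Y^\circ_\xi$, the latter is connected.
\end{proof}

\section{Spectral gaps}\label{sec_gap}

Until the end of the proof of Proposition \ref{prop_transfer}, we assume that every slice is integral. Let $Z=\Delta\bs D'$ be a special subvariety, and write $Y=Y_Z=\Delta\bs Y_\xi$. Functions on $Z$ are also viewed as functions on $D'$. We will use the unfolding identity
\begin{equation}\label{eq_unfold}
\int_Z\left(\int_{Y_\xi}k(\dist(x,y))F(y)\,dy\right)dx=\int_{D'}k(\dist(x,o))\,dx\cdot\int_YF,
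\end{equation}
valid for non-negative functions $k$ on $\bR$ and $F$ on $Y$.

\subsection{Local inequalities}

For $\eta>0$, let $Y^\eta\subset Y$ and $Y_\xi^\eta\subset Y_\xi$ be the subsets where $J\ge\eta$.

\begin{lem}\label{lem_thin}
There are constants $\eta,C>0$ such that, for all $Z$ and all $\varphi\in C^\infty(Z)$,
\[
\int_Y\varphi^2\le C\int_Y|d\varphi|^2+C\int_{Y^\eta}\varphi^2.
\]
\end{lem}

\begin{proof}
The volume of $Y_\xi\cap\overline{B(o,1)}\cap\{J\le2\eta\}$ is upper semicontinuous in $\xi$ by Lemma \ref{lem_cont}(a). It vanishes outside a fixed compact set of frames, and decreases to $0$ with $\eta$. By Dini's theorem, its supremum $v(\eta)$ over all $\xi$ tends to $0$ with $\eta$.

In a standard chart, $Y_\xi$ is an analytic subset of an open set in $\bC^d$, hence a stationary varifold for the Euclidean metric. The Michael--Simon inequality \cite{ms} therefore gives $\|f\|_{2e/(2e-1)}\le C\|df\|_1$ for smooth $f$ supported in a unit ball $B(x,1)$, the norms being taken on $Y_\xi$. Taking $f=\psi^2$ and using H\"older's inequality, we obtain
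\[
\int_{Y_\xi}\psi^2\le Cv(\eta)^{1/e}\int_{Y_\xi}|d\psi|^2
\]
for smooth $\psi$ supported in $B(x,1)\cap\{J\le2\eta\}$.

Let $\theta$ be a smooth function of $J$, equal to $1$ for $J\le\eta$ and to $0$ for $J\ge2\eta$. Apply the last inequality to $\psi=\chi_x\theta\varphi$, where $\chi_x$ is a fixed radial bump function centered at $x$, and integrate over $x\in Z$. By \eqref{eq_unfold},
\[
\int_Y(\theta\varphi)^2\le Cv(\eta)^{1/e}\int_Y\left((\theta\varphi)^2+|d(\theta\varphi)|^2\right),
\]
where $C$ is independent of $\eta$. For small $\eta$, the first term on the right is absorbed by the left. As $d\theta$ is uniformly bounded on $Y$ and vanishes outside $Y^\eta$, the lemma follows.
\end{proof}

Lemma \ref{lem_thin} remains true if $\eta$ is decreased. Transverse points are dense in each slice and persist in nearby slices. By compactness, we may therefore fix $\eta$ and $v_0>0$ so that also
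\begin{equation}\label{eq_vol}
\vol(Y_\xi^\eta\cap B(x,2))\ge v_0\qquad\text{whenever }\dist(x,Y_\xi)\le1.
\end{equation}
The next lemma is where the irreducibility of all slices is used.

\begin{lem}\label{lem_thick}
For every $R>0$, there are $R',C>0$ such that, for all $\xi$, all $x\in D'$, and all $\varphi\in C^\infty(D')$,
\[
\Var_{Y_\xi^\eta\cap B(x,R)}(\varphi)\le C\int_{Y_\xi\cap B(x,R')}|d\varphi|^2.
\]
\end{lem}

\begin{proof}
We may assume that $x=o$, and by compactness that $\xi$ is close to a fixed frame $\xi_0$. The manifold $Y_{\xi_0}^\circ$ is connected, so the compact set $Y_{\xi_0}^\eta\cap\overline{B(o,R)}$ lies in the interior of a compact, connected domain $W\subset Y_{\xi_0}^\circ$ with smooth boundary. For $\xi$ near $\xi_0$, the part of $Y_\xi$ in a fixed thin tubular neighborhood of $W$ is a graph over $W$ with small $C^1$ norm, by the implicit function theorem. This graph contains $Y_\xi^\eta\cap B(o,R)$, because all limit points of these sets as $\xi\to\xi_0$ lie in the interior of $W$. Now apply the Poincar\'e inequality on $W$.
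\end{proof}

\subsection{Random walks}

Let $N=\{x\in Z:\dist(x,Y)<1\}$. We first pass the spectral gap from $Z$ to $N$. Consider the random walk on $D'$, or on $Z$, which jumps to a uniformly chosen point at distance at most $1$.

\begin{lem}\label{lem_return}
From any starting point, the walk on $Z$ almost surely visits $N$ at some positive time. Moreover, there is a sequence $\epsilon_T\to0$, independent of $Z$, such that a walk started in $N$ avoids $N$ at all of the times $1,\ldots,T$ with probability at most $\epsilon_T$.
\end{lem}

\begin{proof}
Let $h_1,h_2,\ldots$ be independent and distributed according to Haar measure on $\{h\in H:\dist(o,ho)\le1\}$. The walk started at $o$ is $h_1\cdots h_jo$. It is within distance less than $1$ of $Y_\xi$ exactly when the frame $\xi_j=\xi h_1\cdots h_j$ lies in
\[
U=\{\xi'\in\cF:\dist(o,Y_{\xi'})<1\},
\]
which is open and relatively compact. Let $p_T(\xi)$ be the probability that $\xi_1,\ldots,\xi_T\notin U$. This is upper semicontinuous in $\xi$ and decreasing in $T$. By Dini's theorem, it suffices to show that $p_T(\xi)\to0$ for each $\xi$.

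Every slice is non-empty, so for each $\xi$ we have $p_T(\xi)<1$ for some $T$. By semicontinuity, on any compact subset of $\cF$ some $p_T$ is bounded away from $1$. Thus, a walk that visits a given compact set infinitely often almost surely enters $U$. This finishes the proof if $X$ is compact.

In general, we use the theorem of Benoist--Quint \cite{bq}. It states that, for a compactly supported step distribution on $G$ whose support generates a group with semisimple Zariski closure, and for any $\xi\in\Gamma\bs G$ and $\epsilon>0$, there is a compact set which contains $\xi_j$ with probability at least $1-\epsilon$ for every $j$. Such a set is visited infinitely often with probability at least $1-\epsilon$, so $\lim_Tp_T(\xi)\le\epsilon$.
\end{proof}

\begin{lem}\label{lem_discrete}
There are constants $T,C>0$, independent of $Z$, with the following property. Let $f$ and $\mathcal E$ be bounded measurable functions on $N$ such that $(f(x)-f(x'))^2\le\mathcal E(x)$ whenever $x,x'\in N$ and $\dist(x,x')\le T$. Then
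\[
\Var_N(f)\le C\int_N\mathcal E.
\]
\end{lem}

\begin{proof}
Let $P$ be the transition operator of the walk, which is self-adjoint on $L^2(Z)$. Let $F$ be a bounded function on $Z$, and let $\bar F$ be its convolution with a fixed smooth radial kernel of integral $1$ supported in the unit ball. Then
\[
(\bar F(x)-F(x))^2+|d\bar F(x)|^2\le C\int_{B(x,1)}(F(y)-F(x))^2\,dy.
\]
Integrating over $Z$ and applying Theorem \ref{thm_tau} to $\bar F$, we find
\begin{equation}\label{eq_walkgap}
\Var_Z(F)\le C_2\langle F,(1-P)F\rangle,
\end{equation}
with $C_2$ independent of $Z$.

Let $F(x)$ be the expected value of $f$ at the first point of $N$ visited by the walk from $x$, so that $F=f$ on $N$. Let
\[
Q_j=1_NP(1_{Z\smallsetminus N}P)^{j-1}1_N
\]
be the operator of first return to $N$ at time $j$. Each $Q_j$ is self-adjoint, and by Lemma \ref{lem_return}, the sum $Q=\sum_{j\ge1}Q_j$ is a Markov operator on $N$. We have $PF=F$ outside $N$, and $PF=Qf$ on $N$. Hence
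\[
\langle F,(1-P)F\rangle=\langle f,(1-Q)f\rangle=\frac12\sum_{j\ge1}\int_N\int_N(f(x)-f(x'))^2\,Q_j(x,dx')\,dx.
\]
The terms with $j\le T$ contribute at most $\frac12\int_N\mathcal E$. For the others, we use the inequality $(f(x)-f(x'))^2\le2(f(x)-a)^2+2(f(x')-a)^2$, the symmetry of $Q_j$, and Lemma \ref{lem_return}. Their contribution is at most $2\epsilon_T\Var_N(f)$. As $\Var_N(f)\le\Var_Z(F)$, the lemma follows from \eqref{eq_walkgap} once $4C_2\epsilon_T\le1$.
\end{proof}

\subsection{Proofs of the main results}

\begin{prop}\label{prop_transfer}
Suppose that every slice is integral. Then there is a $\lambda>0$ such that $\lambda_1(Y_Z)\ge\lambda$ for every special subvariety $Z$ whose domain is a translate of $D'$.
\end{prop}

\begin{proof}
Let $\varphi\in C^\infty(Z)$. For $x\in N$, let $f(x)$ be the mean of $\varphi$ over $Y_\xi^\eta\cap B(x,2)$, which does not depend on the lift of $x$ to $D'$. Let $T$ be as in Lemma \ref{lem_discrete}, let $R'$ be given by Lemma \ref{lem_thick} for $R=T+2$, and set
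\[
\mathcal E(x)=\int_{Y_\xi\cap B(x,R')}|d\varphi|^2.
\]
By \eqref{eq_vol} and Lemma \ref{lem_thick}, we have $(f(x)-f(x'))^2\le C\mathcal E(x)$ for $x,x'\in N$ at distance at most $T$. Lemma \ref{lem_discrete} then gives an $a\in\bR$ with
\[
\int_N(f-a)^2\le C\int_N\mathcal E.
\]
Using \eqref{eq_unfold}, Lemma \ref{lem_thick}, and the volume bound in Lemma \ref{lem_cont}(a), we obtain
\begin{align*}
\int_{Y^\eta}(\varphi-a)^2&\le C\int_N\left(\int_{Y_\xi^\eta\cap B(x,1)}(\varphi-a)^2\right)dx\\
&\le C\int_N\left(\mathcal E+(f-a)^2\right)\le C\int_N\mathcal E\le C\int_Y|d\varphi|^2.
\end{align*}
Finally, Lemma \ref{lem_thin} applied to $\varphi-a$ gives $\Var_Y(\varphi)\le C\int_Y|d\varphi|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_all}]
For each of the finitely many $D'$ with $\dim V\ge2q+1$, every slice is normal and integral by Propositions \ref{prop_zak} and \ref{prop_normal}. Hence each $Y_Z$ is normal and irreducible of the expected dimension, and Proposition \ref{prop_transfer} bounds $\lambda_1(Y_Z)$ from below.
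\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_general}]
For each of the finitely many $D'$ with $q<\dim V$, take $r$, $M$, and $m_1$ from Proposition \ref{prop_loj}, and then $m_0$ from Proposition \ref{prop_isolated}. Let $m$ exceed all of the numbers $m_0$ and $m_1$, and let $s$ lie in the intersection of the dense open sets given by Proposition \ref{prop_loj}. Then every slice is integral, and we conclude again by Proposition \ref{prop_transfer}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_gon}]
Points have zero capacity on a Riemann surface. The inequality $\int|d\varphi|^2\ge\lambda\Var(\varphi)$ therefore extends from functions supported in the smooth locus of $Y_Z$ to all smooth functions on $\widetilde Y_Z$. The inequality of Li--Yau \cite{ly}, which is proven by testing against such functions, then gives
\[
8\pi\gon(\widetilde Y_Z)\ge\lambda\vol(Y_Z).
\]
The curve $Y_Z$ is an integral complete intersection in $Z$, so by adjunction
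\[
2g(\widetilde Y_Z)-2\le\deg\left(K_Z\otimes L^{mc}\right)|_{Y_Z}.
\]
The Chern classes of $K_Z$ and $L$ are represented by invariant forms on $D'$, so the right side is at most $C\vol(Y_Z)$. The corollary follows.
\end{proof}

\end{document}
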